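\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\inN}{\operatorname{int}\mathcal N}

\begin{document}

\title{Thermodynamic Limit and Bulk Local Statistics of Planar Dimer Models with Independent Random Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the dimer model on the square or hexagonal lattice with independent, identically distributed edge weights of arbitrary strength. We prove that for every non-extremal slope there is exactly one translation covariant metastate, and that it consists of a single extremal Gibbs measure determined by the weights (see Theorem \ref{t:meta}). It follows that the quenched measures on tori have a thermodynamic limit. It also follows that, in the liquid part of a general domain, the quenched local statistics at all but a vanishing fraction of sites are those of the Gibbs measure with the local slope (see Theorem \ref{t:loc}). The proof uses no exact formulas. It combines an Imry--Ma argument with a positivity property of convex functions under the Ornstein--Uhlenbeck semigroup.
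\end{abstract}

\section{Introduction}

We study the local structure of a class of random tilings in a random environment, the disordered dimer models. Let $G$ be the square or the hexagonal lattice, and identify a perfect matching $M$ of $G$ with its indicator $(M_e)$. Given a finite set $D$ of edges and a perfect matching $\tau$, the model is the probability law
\begin{equation}\label{model}
\gamma_D^\omega(M\mid\tau)=\frac1{Z_D^\tau}\exp\Big\{\sum_{e\in D}\omega_eM_e\Big\}
\end{equation}
on the perfect matchings that agree with $\tau$ outside $D$. We assume throughout that
\begin{equation}\label{hyp}
\begin{array}{c}
\text{the $\omega_e$ are i.i.d., $\E|\omega_e|<\infty$,}\\
\text{and $\omega_e$ has a lower semicontinuous density.}
\end{array}
\end{equation}
Gaussian, uniform, exponential and log-Gamma variables are allowed, and any positive temperature can be absorbed in $\omega$. Adding a constant to all $\omega_e$ does not change (\ref{model}), so we take $\E\omega_e=0$.

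For constant weights there are two classical asymptotic regimes. In the global regime the height function converges to the solution of a variational problem \cite{CKP}. In the local regime one expects to see an infinite-volume Gibbs measure that depends only on the local slope. These measures were described in \cite{KOS}, and Sheffield \cite{Sh} proved that each non-extremal slope has only one ergodic Gibbs measure. Local convergence was conjectured in \cite{CKP} and proved for lozenge tilings of general domains by Aggarwal \cite{Ag}.

With independent random weights the model is a standard example of a two-dimensional elastic glass \cite{CO,ZLH}, and much less is known. Layered weights are treated by exact methods in \cite{BPZ,MT}, and \cite{MT} raises the case of i.i.d.\ weights as an open problem. Duits and Van Peski \cite{DVP} found an integrable family of independent Gamma weights on the Aztec diamond, and obtained its free energy and the order of fluctuation of its turning points. When monomers are allowed, decay of correlations and existence of the limit are available at positive temperature (see \cite{LS}) and at zero temperature \cite{KR}. Those arguments rely on the monomers, and the pure dimer model appears among the open questions of \cite{LS}. As far as we are aware, under (\ref{hyp}) it was not known even that the quenched probability of one edge converges as the volume grows. Numerical evidence for such convergence at zero temperature is given in \cite{Mi}.

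In this paper we prove the quenched counterparts of the uniqueness theorem and of the local statistics conjecture. Uniqueness is understood in the sense of metastates \cite{AW,NS97}, and local convergence holds at almost all sites.

The difficulty is the following. The swapping method of \cite{Sh} (see also \cite{LT}), together with the argument of Burton and Keane \cite{BK}, shows that two states of the same slope differ by finite loops and at most one infinite path. In \cite{Sh} this last path is removed by a percolation argument that needs positive association and translation invariance of one and the same measure. With random weights, the first property belongs to the quenched law and the second to the averaged law. A single interface of this kind is also the central difficulty for the planar Edwards--Anderson model \cite{NS01}; see \cite{NS25} for recent work. The Imry--Ma argument \cite{IM,AW,DHP} compares averages over states. It does not exclude states that are reshuffled by an arbitrarily small change of all the weights.

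We exclude them by convexity. The average state is a measurable function of the weights, so it is stable under noise. The trace of a product of two non-negative Hessians is non-negative, and this forces the unstable parts of two independent states to be orthogonal. Their stable parts coincide by an Imry--Ma argument. Finally, the height function arranges the states on a circle, which leaves no room for an infinite orthogonal system.

Section 2 deals with the global regime. Its results are preparatory, and they adapt arguments of \cite{CKP,Sh} to random weights. The main theorems are stated and proved in Section 3. In both sections the proofs of lemmas are postponed to the last subsection.

\section{Global regime}

\subsection{Generalities}

Let $q=4$ or $q=3$ be the degree of $G$. Colour the vertices black and white, and choose linear coordinates in which the black vertices form $\Z^2$. Let $\theta_x$ be the translation that takes $x\in\Z^2$ to the origin. The edges fall into $q$ orbits, called types. Faces are identified with their centres. Put $Q_L=[-L,L)^2$, and let $\Lambda_L$ be the set of edges whose black end is in $Q_L$. Constants $C,c,K$ do not depend on the volume.

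The height function $h_M$ is defined on faces. It increases by $M_e-1/q$ when $e$ is crossed with its black end on the left. We require it to be an integer at one fixed face, so it is defined up to an additive integer. Let $\cN$ be the convex hull of the slopes of the $q$ matchings that use a single type of edge. The following facts are classical \cite{CKP,Go}; the existence of $V$ in (iii) is the ergodic theorem.

\begin{proposition}\label{p:h}
(i) Height functions are uniformly Lipschitz. The maximum and the minimum of two of them are height functions.

(ii) If $a:\R^2\to\R$ is Lipschitz and $\nabla a\in\cN$ a.e., there is a height function $h$ with $|h-a|\le C$. Every locally uniform limit of rescaled height functions is such an $a$.

(iii) A stationary random matching a.s.\ has a slope $V\in\cN$, that is, $h_M(f)=V\cdot f+o(|f|)$. The mean slope $\E V$ is the average of the vertices of $\cN$, weighted by the probabilities of the $q$ types.
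\end{proposition}

A \emph{state} is a translation invariant law $\nu$ of $(\omega,M)$ in which $\omega$ has the law (\ref{hyp}). It is \emph{Gibbs} if, for every finite $\Lambda$, the law of $M$ given $\omega$ and $M|_{\Lambda^c}$ is $\gamma^\omega_\Lambda(\cdot\mid M)$. With $H$ denoting Shannon entropy, set
\begin{equation}\label{phi}
\varphi_L(\nu)=\frac1{|Q_L|}\Big(H(M|_{\Lambda_L}\mid\omega)+\E\sum_{e\in\Lambda_L}\omega_eM_e\Big),\qquad
\varphi=\lim_L\varphi_L=\inf_L\varphi_L .
\end{equation}
Conditional entropy given $\omega$ is an infimum of entropies given finite partitions. Hence $\varphi_L$ and $\varphi$ are upper semicontinuous. As usual, $\varphi$ is affine and equals its average over ergodic components (cf.\ \cite[Ch.~15]{Ge}). Define
\[
\sigma(v)=\max\{\varphi(\nu):\ \nu\text{ has mean slope }v\},\qquad v\in\cN .
\]
For $\lambda\in\R^2$, a state is \emph{$\lambda$-optimal} if it maximizes $\varphi+\lambda\cdot\E V$.

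\emph{Pair states}, which are laws of $(\omega,M,M')$, are treated in the same way. One uses the joint entropy, the sum of the energies, the sum of the slopes, and the product of two kernels (\ref{model}). If two $\lambda$-optimal states are coupled independently given $\omega$, the result is a $\lambda$-optimal pair state.

\begin{proposition}\label{p:eq}
(i) The function $\sigma$ is concave, vanishes on $\partial\cN$, and is positive on $\inN$.

(ii) Optimal states and optimal pair states are Gibbs.

(iii) Consider a stationary Gibbs law of countably many matchings, possibly together with other stationary variables. Every invariant event coincides a.s.\ with an event that is insensitive to finite changes of the matchings. Almost surely, every finite change preserves a given a.s.\ property and the value of a given invariant function.
\end{proposition}

\noindent\textbf{Proof.} (i) Concavity holds because $\varphi$ is affine. Mixtures of the one-type matchings, taken independent of $\omega$, give $\sigma\ge0$. Flipping independently a periodic family of disjoint faces of a suitable periodic matching, and shifting at random, gives a state with $\varphi>0$. By concavity, $\sigma>0$ on $\inN$.

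If the mean slope is in $\partial\cN$, at most two neighbouring types occur. These edges form disjoint zigzag lines, each of which has two matchings. Thus $M$ has $e^{O(L)}$ possible restrictions to $\Lambda_L$, and the entropy is $O(L)$. The energy is $o(L^2)$ by truncation of the weights, Hoeffding's inequality and a union bound.

(ii) Suppose that the Gibbs property fails in $\Lambda$. Then there is a finite $\Lambda'\supset\Lambda$, containing all edges adjacent to $\Lambda$, such that the law of $M|_\Lambda$ given $(\omega,M|_{\Lambda'\setminus\Lambda})$ has mean relative entropy $\varepsilon>0$ with respect to $\gamma_\Lambda^\omega$. Take a periodic family of disjoint translates of $\Lambda'$, and resample the corresponding translates of $\Lambda$ one by one according to (\ref{model}). Each step inside $\Lambda_L$ increases the bracket in (\ref{phi}) by at least $\varepsilon$, by convexity of relative entropy. The slope does not change. After a random shift we get a better state, which is a contradiction. The proof for pairs is the same.

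(iii) Approximate an invariant event by local events and shift them to infinity. This gives the first claim. The second follows because a Gibbs law is quasi-invariant under finite changes. \qed

\medskip
The symmetric difference $M\triangle M'$ consists of vertex-disjoint finite \emph{loops} and bi-infinite \emph{paths}. The paths cut the plane into unbounded \emph{regions}. The \emph{degree} of a region is the number of paths on its boundary. If there is at least one path, each face is surrounded by finitely many loops, and
\begin{equation}\label{dec}
h_{M'}-h_M=\chi+\ell .
\end{equation}
Here $\chi$ is constant on regions and changes by $\pm1$ across paths, while $\ell(f)$ is the signed number of loops around $f$. A loop is \emph{negative} if it contributes $-1$. To \emph{reverse} a loop or a path means to exchange $M$ and $M'$ on it; this preserves $M+M'$. We use three observations.

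\smallskip
(a) Call a face \emph{free} if no loop surrounds it. The free faces of a region $U$ form an infinite set $U^\circ$, which contains all faces of $U$ that have an edge on a path. This set is connected through edges outside $M\triangle M'$, since one can walk around the outermost loops.

(b) If the two height functions are changed on finitely many faces, only finitely many loops are created or destroyed. Hence $\chi$ changes only on a bounded set.

(c) A stationary family of loops does not contribute to the slope. Indeed, along a straight dual path of length $N$, the loops of diameter at most $R$ contribute at most $CR$. The expected number of crossings with larger loops is at most $\varepsilon_RN$, where $\varepsilon_R\to0$.

\subsection{Basic results and their proofs}

\begin{theorem}\label{t:one}
(i) Consider an optimal pair state in which the average of the two slopes is a.s.\ in $\inN$. Then a.s.\ $M\triangle M'$ contains at most one path, and the two slopes are equal.

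(ii) If $\sigma(w)+\lambda\cdot w$ is maximal at $w=v\in\inN$, then every $\lambda$-optimal state has slope $v$ a.s. Consequently $\sigma(\frac{v+v'}2)>\frac12(\sigma(v)+\sigma(v'))$ whenever $v\in\inN$ and $v'\ne v$.

(iii) A Gibbs state that has slope $v\in\inN$ a.s.\ satisfies $\varphi=\sigma(v)$.
\end{theorem}

We next describe the domains. Let $\Omega$ be a Jordan domain whose boundary has zero area. Let $D_N$ be sets of edges that differ from the set of edges in $N\Omega$ only within distance $o(N)$ of $N\partial\Omega$. Let $\tau_N$ be deterministic perfect matchings of $G$ such that $h_{\tau_N}(N\cdot)/N\to a$ locally uniformly. Aztec diamonds, hexagons and even rectangles are of this form. Write
\begin{equation}\label{PN}
P_N^\omega=\gamma^\omega_{D_N}(\cdot\mid\tau_N),\qquad Z_N=Z_{D_N}^{\tau_N},\qquad \mathcal E[h]=\int_\Omega\sigma(\nabla h)\,dy .
\end{equation}
Let $\mathcal A$ be the set of Lipschitz functions $h$ with $\nabla h\in\cN$ a.e.\ and $h=a$ off $\Omega$. Let $Y$ be uniformly distributed in $\Omega$ and independent of everything else.

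\begin{theorem}\label{t:var}
(i) $N^{-2}\E\log Z_N\to\max_{\mathcal A}\mathcal E$.

(ii) The liquid set $\mathcal L=\{y\in\Omega:\nabla h(y)\in\inN\}$ and the values of $\nabla h$ on it are the same, up to null sets, for all maximizers $h$.

(iii) Let $M$ have law $P^\omega_N$. Suppose that $(Y,\theta_{\lfloor NY\rfloor}(\omega,M))$ converges in law along a subsequence. Then for a.e.\ $y\in\mathcal L$, the limit conditioned on $Y=y$ is a state that has slope $\nabla h(y)$ a.s.
\end{theorem}

The proofs use three lemmas, which are proved in Subsection \ref{s:aux2}. A \emph{raising cycle} of $M$ is an alternating cycle whose flip increases $h_M$ by one inside it.

\begin{lemma}\label{l:wall}
Suppose that $h_M(f)=v\cdot f+o(|f|)$ with $v\in\inN$. Then for large $L$ the square $Q_{3L}$ contains at least $c(v)L$ disjoint raising cycles of $M$ that have $\Lambda_L$ strictly inside them.
\end{lemma}

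Given $(M,M')$, let $M^*$ be the first matching of the pair obtained by making all loops negative. Let $\mathcal C$ be a raising cycle of $M^*$. The \emph{surgery along $\mathcal C$} first makes negative the loops that share a vertex with $\mathcal C$. After this, $\mathcal C$ is a raising cycle of the first matching, and the surgery flips it there. The whole operation is a finite change.

\begin{lemma}\label{l:surg}
Suppose that $\chi$ in (\ref{dec}) takes the values $0$ and $1$ only, and that some path has an edge strictly inside $\mathcal C$. After the surgery along $\mathcal C$, the following hold.

(i) No path has an edge strictly inside $\mathcal C$.

(ii) The new function $\chi$ again takes the values $0$ and $1$. Let $U_1\ne U_2$ be old regions with $\chi=0$, each having a boundary edge strictly inside $\mathcal C$. Then some new region with $\chi=0$ has degree at least $\deg U_1+\deg U_2$.
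\end{lemma}

\begin{lemma}\label{l:glue}
For $v\in\inN$ and $\delta>0$ there is $\varepsilon>0$ such that, for large $L$,
\[
\E\inf_\tau\log Z^\tau_{\Lambda_L}\ge|Q_L|(\sigma(v)-\delta).
\]
The infimum is over all $\tau$ that have a height function with $|h_\tau(f)-v\cdot f|\le\varepsilon L$ on $Q_{2L}$.
\end{lemma}

\noindent\textbf{Proof of Theorem \ref{t:one}.} (i) We first show that in any stationary pair all regions have degree at most $2$. Otherwise, with positive probability some square $Q_r$ contains a \emph{tripod}: a tree drawn in one region, with its three leaves on three different paths. By stationarity, $Q_L$ then contains $t$ disjoint tripods with $\E t\ge cL^2$. The number $m$ of paths that meet $Q_L$ is at most $CL$. Contracting the tripods and the paths gives a simple planar bipartite graph with $t+m$ vertices and $3t$ edges. Hence $3t\le2(t+m)$, which is impossible for large $L$.

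Now colour the regions $0$ and $1$ alternately, choosing one of the two colourings by a fair coin. Reverse paths as necessary so that $\chi$ equals the colour. The energy and the sum of the slopes do not change. The entropy in $\Lambda_L$ decreases by at most $CL$, because the old configuration is recovered from the new one using one bit for each arc that reaches the boundary. So the new pair state is optimal, hence Gibbs. Since $\chi$ is bounded, (c) shows that $M$, $M'$ and $M^*$ now have a common slope. It is the average of the old slopes, so it lies in $\inN$.

Suppose that with positive probability there are at least two paths. Then with positive probability there are two regions of colour $0$; when there are exactly two paths this follows from the coin. Let $U_1$ be a region of colour $0$ with the largest degree, and let $U_2$ be another region of colour $0$. For large $L$, the set $\Lambda_L$ contains boundary edges of both. By Lemmas \ref{l:wall} and \ref{l:surg}, a finite change increases the largest degree of a region on which $\chi$ is minimal. This quantity is a translation invariant function of the pair, so we contradict Proposition \ref{p:eq}(iii).

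Thus there is at most one path. By (c), the original slopes are equal.

(ii) A state with mean slope $v$ and $\varphi=\sigma(v)$ is $\lambda$-optimal, and so are its ergodic components. Since $\sigma(v)>0$, one of these components has a slope $v_1\in\inN$. Couple it, independently given $\omega$, with any ergodic $\lambda$-optimal state. By (i), the latter has slope $v_1$ too. Hence all $\lambda$-optimal states have slope $v_1=v$, and $v$ is the only maximum point. Applying this at $(v+v')/2$ gives the strict inequality.

(iii) Conditioning also on $M|_{\Lambda_L^c}$ decreases entropy, so $|Q_L|\varphi_L\ge\E\log Z^M_{\Lambda_L}$. With probability tending to one, $M$ is admissible in Lemma \ref{l:glue}, whose proof uses only (i) and (ii). The complementary event contributes $o(L^2)$, because $|\log Z_{\Lambda_L}^\tau|\le\sum_{e\in\Lambda_L}(1+|\omega_e|)$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{t:var}.} Fix $h\in\mathcal A$, and let $g_N$ be a height function within $C$ of $Nh(\cdot/N)$. Work in a large disc of radius $O(N)$. On the faces of this disc that are adjacent to edges outside $D_N$, we have $|g_N-h_{\tau_N}|\le k_N$ with an integer $k_N=o(N)$. The median of $g_N-k_N$, $h_{\tau_N}$ and $g_N+k_N$ therefore defines a deterministic matching $\tau_N'$. It agrees with $\tau_N$ off $D_N$, and its rescaled height function tends to $h$.

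Fix $\delta>0$, and recall that $\sigma=0$ on $\partial\cN$. By Rademacher's theorem and Vitali's covering theorem, there are finitely many disjoint closed squares $S_j\subset\Omega$, with centres $y_j$, such that:
\begin{itemize}
\item $\nabla h(y_j)\in\inN$ and $\sum_j|S_j|\sigma(\nabla h(y_j))\ge\mathcal E[h]-\delta$;
\item near $S_j$, the function $h$ is as close to its tangent plane as Lemma \ref{l:glue} requires.
\end{itemize}
Keep in $Z_N$ only the matchings that agree with $\tau'_N$ outside the squares $NS_j$. The energy outside the squares has mean zero. Lemma \ref{l:glue} then gives, after $\delta\to0$,
\begin{equation}\label{low}
\liminf N^{-2}\E\log Z_N\ge\sup_{\mathcal A}\mathcal E .
\end{equation}

Now take a subsequence as in (iii) along which the rescaled mean height also converges, to some $h\in\mathcal A$. Let $\nu_y$ be the limit law conditioned on $Y=y$. A shift of $Y$ by $O(1/N)$ changes its law by $o(1)$ in total variation, so $\nu_y$ is a state for a.e.\ $y$. Summation by parts shows that its mean slope is $\nabla h(y)$.

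The quantity $\E\log Z_N$ is the conditional entropy of $M$ given $\omega$, plus its mean energy. Tile the plane by translates of $Q_L$, use subadditivity of entropy, and average over the position of the tiling. By upper semicontinuity of the entropy given $(Y,\omega)$,
\[
\limsup N^{-2}\E\log Z_N\le\int_\Omega\varphi_L(\nu_y)\,dy\ \underset{L\to\infty}{\longrightarrow}\ \int_\Omega\varphi(\nu_y)\,dy\le\mathcal E[h].
\]
Together with (\ref{low}), this proves (i). It also shows that $h$ is a maximizer and that $\varphi(\nu_y)=\sigma(\nabla h(y))$ a.e. So (iii) follows from Theorem \ref{t:one}(ii). Finally, (ii) follows by applying the strict inequality of that theorem to the average of two maximizers. \qed

\subsection{Auxiliary results}\label{s:aux2}

\textbf{Proof of Lemma \ref{l:wall}.} Choose $\rho>0$ such that the disc of radius $\rho$ about $v$ lies in $\cN$. Let $g$ be a height function within $C$ of $v\cdot y+\rho(5L/2-|y|_\infty)$, and put $k=\lfloor\rho L/4\rfloor$. For large $L$ we have $g\ge h_M+k$ on $Q_{2L}$, and $g\le h_M$ on $Q_{3L}\setminus Q_{11L/4}$. Consider the height function equal to $\max(h_M,\min(g,h_M+k))$ on $Q_{3L}$ and to $h_M$ elsewhere. It exceeds $h_M$ by exactly $k$ on $Q_{2L}$. Its matching differs from $M$ by disjoint alternating cycles in $Q_{3L}$ that avoid $\Lambda_L$. At least $k$ of them are raising cycles around $\Lambda_L$. \qed

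\medskip
\noindent\textbf{Proof of Lemma \ref{l:surg}.} Let $d$ and $\tilde d=\tilde\chi+\tilde\ell$ be the height differences before and after the surgery. Clearly $\tilde d\le d$. By (b), $\tilde\chi=\chi$ far away. Since regions are unbounded, $\tilde\chi\in\{0,1\}$ everywhere.

Let $f$ be a face inside $\mathcal C$ with an edge on $\mathcal C$. No loop surrounds all of $\mathcal C$, because a path enters $\mathcal C$. So every old loop around $f$ shares a vertex with $\mathcal C$ and has been made negative. Hence $\tilde d(f)\le\chi(f)-1\le0$.

Suppose that a new path had an edge strictly inside $\mathcal C$. One of the two adjacent faces would be free with $\tilde\chi=1$. By (a), it would be joined to infinity through faces on which $\tilde d=1$. One of those faces would be a face $f$ as above, which is impossible. This proves (i).

On the infinite connected set $U_1^\circ$ we have $\tilde d\le d=0$. If a face of $U_1^\circ$ had $\tilde\chi=1$, a dual path from it to infinity within $U_1^\circ$ would reach a free face of the same new region, where $\tilde d=1$. So $\tilde\chi=0$ on $U_1^\circ$, and $U_1^\circ$ lies in a single new region. The same holds for $U_2^\circ$.

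Both sets contain faces inside $\mathcal C$. By (i), they lie in the same new region $W$. Each boundary path of $U_1$ or $U_2$ has two ends, and the far parts of these ends lie on boundary paths of $W$. So the boundary of $W$ contains $2(\deg U_1+\deg U_2)$ disjoint rays, which proves (ii). \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{l:glue}.} Let $\rho$ be as in the proof of Lemma \ref{l:wall}. Let $g^\pm$ be height functions within $C$ of
\[
v\cdot y\pm\big(\rho(L-|y|_\infty)-2\varepsilon L\big).
\]
Put $L'=\lfloor(1-5\varepsilon/\rho)L\rfloor$. Suppose that $h_\tau$ and another height function $h$ are both within $\varepsilon L$ of $v\cdot y$ on $Q_{2L}$. The median of $\min(h_\tau,g^-)$, $h$ and $\max(h_\tau,g^+)$ equals $h_\tau$ near $\partial Q_L$, and equals $h$ near $Q_{L'}$.

Let $\mathcal S$ be the set of restrictions to $\Lambda_{L'}$ of the matchings of all such $h$. We have shown that every element of $\mathcal S$ extends to a matching counted in $Z^\tau_{\Lambda_L}$. Thus
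\[
\inf_\tau\log Z^\tau_{\Lambda_L}\ge\log Z_{\mathcal S}-\sum_{e\in\Lambda_L\setminus\Lambda_{L'}}|\omega_e|,\qquad
Z_{\mathcal S}=\sum_{m\in\mathcal S}e^{\omega\cdot m}.
\]
Take a state $\nu$ with mean slope $v$ and $\varphi(\nu)=\sigma(v)$. By Theorem \ref{t:one}(ii), $\nu(M|_{\Lambda_{L'}}\in\mathcal S)\to1$. Split the entropy according to this event, and apply the Gibbs variational inequality on each part. This gives
\[
|Q_{L'}|\sigma(v)\le|Q_{L'}|\varphi_{L'}(\nu)\le\E\log Z_{\mathcal S}+o(L^2).
\]
It remains to take $\varepsilon$ small. \qed

\section{Bulk local statistics}

\subsection{Generalities}

Let $\Gamma$ be a probability measure on matchings, let $\Lambda$ be finite, and let $u\in\R^\Lambda$. Write $T_u\Gamma$ for the probability measure proportional to $e^{u\cdot M}\Gamma(dM)$, and put $\Gamma_e=\Gamma(M_e=1)$.

Following \cite{AW}, a \emph{metastate} is a translation invariant law of a pair $(\omega,\Gamma)$ with these properties. The weights $\omega$ have the law (\ref{hyp}). The measure $\Gamma$ is a.s.\ a Gibbs measure for $\omega$. For every finite $\Lambda$,
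\begin{equation}\label{cov}
(\omega_{\Lambda^c},\,T_{-\omega_\Lambda}\Gamma)\quad\text{is independent of}\quad\omega_\Lambda .
\end{equation}
Condition (\ref{cov}) holds for finite-volume measures whose boundary conditions do not depend on the weights, and it passes to limits in law. Drawing $M$ from $\Gamma$ gives a Gibbs state. We say that the metastate \emph{has slope $v$} if this state has slope $v$ a.s.

\begin{theorem}\label{t:meta}
Assume (\ref{hyp}) and let $v\in\inN$. There is exactly one metastate of slope $v$. Under it, $\Gamma$ is a measurable function $\mu_v^\omega$ of the weights, and $\mu^\omega_v$ is a.s.\ an extremal Gibbs measure. The superposition of two independent samples of $\mu_v^\omega$ a.s.\ contains no infinite path.
\end{theorem}

To describe the tori, fix a subgroup $\mathbb L\subset\Z^2$ of finite index that preserves some matching of slope $0$. For the square lattice one may take the translations whose two Cartesian coordinates are even. Let $P^{\omega}_{N,\mathrm{per}}$ be the dimer measure on $G/N\mathbb L$, with the weights taken from a fundamental parallelogram centred at the origin.

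\begin{theorem}\label{t:loc}
Assume (\ref{hyp}), and let $A$ be an event that depends on finitely many edges.

(i) For the measures (\ref{PN}), with $\mathcal L$ and $h$ as in Theorem \ref{t:var},
\[
\lim_{N\to\infty}\int_{\mathcal L}\E\Big|P_N^\omega\big(\theta_{\lfloor Ny\rfloor}M\in A\big)-\mu^\omega_{\nabla h(y)}\big(\theta_{\lfloor Ny\rfloor}M\in A\big)\Big|\,dy=0 .
\]

(ii) On tori, $\lim_{N\to\infty}\E\big|P^\omega_{N,\mathrm{per}}(A)-\mu_0^\omega(A)\big|=0$.
\end{theorem}

\begin{remark}
Extremality means that quenched correlations decay. For a.e.\ $\omega$, the quantity $\mu_v^\omega(A\cap B)-\mu_v^\omega(A)\mu_v^\omega(B)$ tends to zero as $L\to\infty$, uniformly over events $B$ that depend on the edges outside $\Lambda_L$. The proofs give no rates. We make no claim about zero temperature, about boundary conditions chosen as functions of the weights, or about convergence in (i) at every individual point.
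\end{remark}

\subsection{Proof of basic results}

\textbf{Proof of Theorem \ref{t:meta}.} Fix a metastate of slope $v$. We will show that $\Gamma$ is extremal and is a function of $\omega$. Uniqueness then follows, because the even mixture of two metastates of slope $v$ is again such a metastate. Existence is established in the proof of Theorem \ref{t:loc}.

\smallskip
\emph{Replicas.} A lower semicontinuous density is a mixture of uniform densities on intervals of length at most one. Indeed, its superlevel sets are countable unions of intervals. Hence, on a larger probability space,
\[
\omega_e=\alpha_e+\beta_e\psi(z_e),\qquad 0<\beta_e\le1 .
\]
Here $\psi$ is the standard normal distribution function. The \emph{marks} $(\alpha_e,\beta_e,z_e)$ are i.i.d., and $z_e$ is a standard Gaussian independent of $(\alpha_e,\beta_e)$. Put $s_e=\beta_e\psi'(z_e)\in(0,1)$, and note that $|\psi''|\le1$.

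Given the marks, let $\Gamma^1,\Gamma^2,\dots$ be independent samples from the law of $\Gamma$ given $\omega$. Given all of these, draw independent matchings $M^i$ and $\hat M^i$ from $\Gamma^i$. Put
\[
\pi^i=\lim_L\gamma^\omega_{\Lambda_L}(\cdot\mid M^i),\qquad\hat\pi^i=\lim_L\gamma^\omega_{\Lambda_L}(\cdot\mid\hat M^i).
\]
These limits exist a.s.\ and are extremal Gibbs measures \cite[Ch.~7]{Ge}. Let $\mathcal T$ be the $\sigma$-field generated by the marks, the $\Gamma^i$, and the events insensitive to finite changes of the matchings. By backward martingale convergence, given $\mathcal T$ the matchings are independent, with laws $\pi^i$ and $\hat\pi^i$.

For bounded stationary edge fields define
\[
\langle a,a'\rangle=\lim_{L\to\infty}\frac1{|\Lambda_L|}\sum_{e\in\Lambda_L}s_e^2a_ea'_e,\qquad\|a\|^2=\langle a,a\rangle .
\]
In this bracket a measure stands for its field of edge probabilities. By the ergodic theorem, the bracket is a conditional expectation given the invariant $\sigma$-field $\mathcal I$. So $\|a\|=0$ a.s.\ implies $a=0$ a.s. By Proposition \ref{p:eq}(iii), $\mathcal I\subset\mathcal T$ up to null sets. Hence, in the bracket of two different matchings, each matching may be replaced by its conditional law given $\mathcal T$.

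By Theorem \ref{t:one}, $M^i\triangle M^j$ has at most one path. Let $p_{ij}$ be the asymptotic fraction of edges that lie on it.

\begin{lemma}\label{l:cpt}
Among any $k+1$ of the matchings $M^i$ there are a.s.\ two with $p_{ij}\le C/k$.
\end{lemma}

\noindent This lemma and the next two are proved in Subsection \ref{s:aux3}.

Reversing the loop through an edge $e$ preserves the law given $\mathcal T$. So $|\pi_e^i-\pi^j_e|$ is at most the conditional probability that $e$ lies on the path. Therefore $\|\pi^i-\pi^j\|^2\le p_{ij}$. By Lemma \ref{l:cpt}, the set $\{\pi^i\}$ is a.s.\ totally bounded for $\|\cdot\|$, and so is $\{\hat\pi^i\}$. An orthogonal sequence in a totally bounded set tends to zero. We obtain the following principle.

\begin{itemize}
\item[$(*)$] Let $a^1,a^2,\dots$ be fields, each a difference of two of the fields $\pi^i,\hat\pi^i$. If they are a.s.\ pairwise orthogonal and their norms have a common law, then $a^1=0$ a.s.
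\end{itemize}

\emph{Convex free energies.} Let $\Lambda=\Lambda_L$, $n=|\Lambda|$ and $z=(z_e)_{e\in\Lambda}$. Let $\mathcal O$ be generated by all the marks other than $z$, and put $\xi^i=T_{-\omega_\Lambda}\Gamma^i$. By (\ref{cov}), given $\mathcal O$ the measures $\xi^i$ are i.i.d.\ and independent of the standard Gaussian vector $z$. Define functions on $\R^\Lambda$ by
\begin{equation}\label{F}
\begin{gathered}
F_i(z)=\log\int\exp\Big\{\sum_{e\in\Lambda}\big(\alpha_e+\beta_e\psi(z_e)\big)M_e\Big\}\,\xi^i(dM)+\frac{|z|^2}2,\\
\bar F(z)=\E[F_i(z)\mid\mathcal O].
\end{gathered}
\end{equation}
Let $\Sigma^i$ be the covariance matrix of $M|_\Lambda$ under $\Gamma^i$, and let $S=\operatorname{diag}(s_e)$. Then
\begin{equation}\label{der}
\partial_eF_i=s_e\Gamma^i_e+z_e,\qquad
\nabla^2F_i=S\Sigma^iS+\operatorname{diag}\big(1+\beta_e\psi''(z_e)\Gamma_e^i\big)\ge0 .
\end{equation}
Moreover,
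\begin{equation}\label{b}
\partial_e\bar F=b_e:=s_e\E[\Gamma_e\mid\omega]+z_e .
\end{equation}
The field $b$ is a stationary, square integrable function of the marks, and it does not depend on $L$.

Write $\E_z$ for the average over $z$ alone, and $U_t$ for the Ornstein--Uhlenbeck semigroup in $z$. Put
\[
R_t(F,F')=\E_z\big[\nabla F\cdot\nabla F'-U_t\nabla F\cdot U_t\nabla F'\big].
\]
Differentiating in $t$, as is usual in the study of disorder chaos \cite{Ch}, we get
\begin{equation}\label{pos}
R_t(F_i,F_j)=2\int_0^te^{-2r}\,\E_z\operatorname{tr}\big(U_r\nabla^2F_i\cdot U_r\nabla^2F_j\big)\,dr\ge0 .
\end{equation}
The sign holds because both matrices are non-negative, by (\ref{der}).

Let $\tilde U_t$ be the semigroup acting on all the variables $z_e$ of the lattice. Put $\varepsilon(t)=\max_e\E[b_e^2-(\tilde U_tb_e)^2]$. This is a maximum over $q$ types, so $\varepsilon(t)\to0$ as $t\to0$ by strong continuity. Also $\E(U_tb_e)^2\ge\E(\tilde U_tb_e)^2$. Bilinearity, the independence of $\xi^i$ and $\xi^j$, and (\ref{pos}) now give the main estimate:
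\begin{equation}\label{main}
\E|R_t(F_i,F_j)|=\E R_t(F_i,F_j)=\E R_t(\bar F,\bar F)\le n\,\varepsilon(t),\qquad i\ne j .
\end{equation}
We need two more facts.

\begin{lemma}\label{l:hess}
As $L\to\infty$, $\E\|\nabla^2\bar F\|^2_{\mathrm{HS}}=o(n^2)$.
\end{lemma}

\begin{lemma}\label{l:IM}
For every fixed $t>0$, $\E|U_t\nabla F_i-U_t\nabla\bar F|^2=o(n)$ as $L\to\infty$.
\end{lemma}

\emph{The extremal components of $\Gamma$ have equal edge probabilities.} Let $\bar\Sigma=\E[\Sigma^i\mid\omega]$. By conditional independence,
\[
\E\Big(\sum_{e\in\Lambda}s_e^2(M^1_e-\hat M^1_e)(M^2_e-\hat M^2_e)\Big)^2=4\,\E\|S\bar\Sigma S\|_{\mathrm{HS}}^2 .
\]
By (\ref{der}), $S\bar\Sigma S$ differs from $\nabla^2\bar F$ by a bounded diagonal matrix. So the right side is $o(n^2)$ by Lemma \ref{l:hess}. Hence $\langle\pi^1-\hat\pi^1,\pi^2-\hat\pi^2\rangle=0$ a.s.

Applying $(*)$ to $a^i=\pi^i-\hat\pi^i$ gives $\pi^i_e=\hat\pi^i_e$. Given $(\omega,\Gamma^i)$, these two numbers are i.i.d.\ with mean $\Gamma_e^i$. Thus
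\begin{equation}\label{pure}
\pi^i_e=\Gamma^i_e\quad\text{for all $e$, a.s.}
\end{equation}

\emph{Different samples of $\Gamma$ have equal edge probabilities.} Put
\[
X=\langle\Gamma^1-\Gamma^2,\Gamma^3-\Gamma^4\rangle,\qquad X_L=\frac1n(\nabla F_1-\nabla F_2)\cdot(\nabla F_3-\nabla F_4).
\]
By (\ref{der}) and the ergodic theorem, $X_L\to X$ in $L^1$.

By (\ref{pure}), $X$ equals $W:=\langle M^1-M^2,M^3-M^4\rangle$ a.s. The limit defining $W$ does not involve the finitely many $s_e$ with $e\in\Lambda$. The measures $\Gamma^i$ and $\xi^i$ are equivalent. Therefore $X=\int W\,d(\xi^1\otimes\dots\otimes\xi^4)$, and this does not depend on $z$. It follows that
\[
\E|X|\le\E|X-X_L|+\E|\E_zX_L| .
\]
On the other hand,
\[
n\,\E_zX_L=R_t(F_1-F_2,F_3-F_4)+\E_z\big[U_t\nabla(F_1-F_2)\cdot U_t\nabla(F_3-F_4)\big].
\]
The first term has $L^1$ norm at most $4n\varepsilon(t)$, by (\ref{main}). The second is $o(n)$ in $L^1$, by Lemma \ref{l:IM}. Letting $L\to\infty$ and then $t\to0$, we find $X=0$ a.s. Now (\ref{pure}) and $(*)$, with $a^i=\pi^{2i-1}-\pi^{2i}$, give
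\begin{equation}\label{edges}
\pi^1_e=\pi^2_e\quad\text{for all $e$, a.s.}
\end{equation}

\emph{From edge probabilities to measures.} Fix a finite $\Lambda$. The measure $\zeta^i=T_{-\omega_\Lambda}\pi^i$ is the limit of the kernels (\ref{model}) with the weights in $\Lambda$ set to zero. It is therefore a function of $\omega_{\Lambda^c}$ and $M^i$.

We may draw $M^i$ from $\xi^i$ instead of $\Gamma^i$ without changing null sets. After this change, $(\zeta^1,\zeta^2)$ is independent of $\omega_\Lambda$, by (\ref{cov}). By (\ref{edges}) and Fubini's theorem, a.s.\ the two analytic functions
\[
u\mapsto\log\int e^{u\cdot M}\zeta^i(dM),\qquad u\in\R^\Lambda,\quad i=1,2,
\]
have the same gradient on a set of positive Lebesgue measure. Both vanish at $0$, so they coincide. Hence $\zeta^1$ and $\zeta^2$ have the same marginal on $\Lambda$, and so do $\pi^1$ and $\pi^2$.

Since $\Lambda$ is arbitrary, $\pi^1=\pi^2$ a.s. These measures are independent given $\omega$, so they equal a function $\mu_v^\omega$ of $\omega$. It is extremal, and $\Gamma^1=\E[\pi^1\mid\omega,\Gamma^1]=\mu_v^\omega$.

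Finally, $p_{ij}$ is $\mathcal T$-measurable, and given $\mathcal T$ the pair $(M^i,M^j)$ has law $\mu^\omega_v\otimes\mu_v^\omega$. So $p_{ij}$ is a function of $\omega$, the same for all $i\ne j$. By Lemma \ref{l:cpt} it is zero. By stationarity, there is then no infinite path. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{t:loc}.} (i) Every subsequence has a further subsequence along which
\[
\big(Y,\ \theta_{\lfloor NY\rfloor}\omega,\ \theta_{\lfloor NY\rfloor}P^\omega_N\big)
\]
converges in law, say to $(Y,\omega,\Gamma)$. For each fixed $\Lambda$, the Gibbs property and (\ref{cov}) hold before the limit whenever $\Lambda+\lfloor NY\rfloor\subset D_N$. Both properties can be expressed by bounded continuous test functions. Translation invariance follows as in the proof of Theorem \ref{t:var}. So for a.e.\ $y$, the law of $(\omega,\Gamma)$ given $Y=y$ is a metastate. By Theorem \ref{t:var}(iii), it has slope $\nabla h(y)$ for a.e.\ $y\in\mathcal L$.

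In particular, take $a(y)=v\cdot y$ with $v\in\inN$. Jensen's inequality shows that $a$ is a maximizer. Thus a metastate of slope $v$ exists, which completes the proof of Theorem \ref{t:meta}.

In general, that theorem gives $\Gamma=\mu^\omega_{\nabla h(Y)}$ on the event $\{Y\in\mathcal L\}$. The law of $(Y,\theta_{\lfloor NY\rfloor}\omega)$ does not depend on $N$. We may therefore approximate the measurable functions $\mathbf 1_{\mathcal L}(y)$ and $\mathbf 1_{\mathcal L}(y)\mu^\omega_{\nabla h(y)}(A)$ in $L^1$ by continuous ones, and pass to the limit. The integral in (i) tends to zero along the chosen subsequence, hence along the whole sequence.

(ii) Any limit in law of $(\omega,P^\omega_{N,\mathrm{per}})$ is a metastate. Let $\nu$ be the corresponding state. Pack the torus with translates of $Q_L$, and use the periodic matching of slope $0$ as their boundary condition. Lemma \ref{l:glue} shows that the free energy per unit area has lower limit at least $\sigma(0)$. By subadditivity and upper semicontinuity, its upper limit along the subsequence is at most $\varphi(\nu)$. Hence $\varphi(\nu)\ge\sigma(0)$.

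The concave function $\sigma$ is invariant under the rotation of order $q$ about a black vertex, so it is maximal at $0$. Thus $\nu$ is $0$-optimal, and it has slope $0$ by Theorem \ref{t:one}(ii). We conclude as in (i). \qed

\subsection{Auxiliary results for Theorem \ref{t:meta}}\label{s:aux3}

\textbf{Proof of Lemma \ref{l:cpt}.} Call the matchings $M^0,\dots,M^k$. It suffices to work on the invariant event that every pair has exactly one path.

For each pair let $\chi_{ij}\in\{0,1\}$ be the indicator of the region on which the function $\chi$ of (\ref{dec}) is larger. Fix $h_0=h_{M^0}$, and normalize $h_i=h_{M^i}$ so that $h_i-h_0=\chi_{0i}+\ell_{0i}$. Then
\[
h_j-h_i=n_{ij}+\chi_{ij}+\ell_{ij},
\]
where $n_{ij}$ is a translation invariant integer. Fix a face $f$, and put
\[
X_i=h_i(f)-h_0(f),\qquad\delta_{ij}=\Prob(\chi_{ij}(f)=1\mid\mathcal I).
\]

Let $1\le i<j\le k$. Exchange $M^i$ and $M^j$ on and inside the outermost loop of $M^i\triangle M^j$ around $f$, if there is one. This map is an involution and a finite change, and it preserves $M^i+M^j$. So it preserves the law given $\mathcal I$. By (b), it does not affect the normalizations.

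Just outside the loop we have $h_j-h_i=n_{ij}+\chi_{ij}(f)$. The map therefore turns $X_j$ into $X_i+n_{ij}+\chi_{ij}(f)$, and these two variables have the same law given $\mathcal I$. Summing over integer thresholds, we get the absolutely convergent identity
\[
\sum_{t\in\Z}\big[\Prob(X_j\ge t\mid\mathcal I)-\Prob(X_i\ge t\mid\mathcal I)\big]=n_{ij}+\delta_{ij}.
\]
The left side is additive along chains of indices. With $\delta_{11}=0$, it follows that $\delta_{ij}\equiv\delta_{1j}-\delta_{1i}\pmod 1$. Two of the $k$ points $\delta_{1i}\in\R/\Z$ are within $1/k$ of each other. For that pair, $\min(\delta_{ij},1-\delta_{ij})\le1/k$.

Every edge of the path lies within a bounded distance of a translate of $f$ in each of the two regions. For the hexagonal lattice this is clear. For the square lattice, the faces form two orbits, and each face has a neighbour in its own region, which belongs to the other orbit. Hence $p_{ij}\le C\min(\delta_{ij},1-\delta_{ij})\le C/k$. \qed

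\medskip
\noindent\textbf{Proof of Lemma \ref{l:hess}.} Let $a_k$ be the mean square norm of the component of degree $k$ in the Hermite expansion of $\nabla\bar F$ in $z$. Then $\E\|\nabla^2\bar F\|_{\mathrm{HS}}^2=\sum_kka_k$, and $\sum_ka_k\le Cn$.

The third derivatives of $\bar F$ are bounded by a constant, since $M_e\in\{0,1\}$ and $\psi$ has bounded derivatives. So $\sum_kk(k-1)a_k\le Cn^3$. By (\ref{main}), $\sum_k(1-e^{-2kt})a_k\le n\varepsilon(t)$, and hence $\sum_{k>1/t}a_k\le2n\varepsilon(t)$. For $t<1$, the Cauchy--Schwarz inequality gives
\[
\sum_kka_k\le\frac{Cn}t+\Big(\sum_{k>1/t}a_k\Big)^{1/2}\Big(\sum_{k>1/t}k^2a_k\Big)^{1/2}\le\frac{Cn}t+Cn^2\sqrt{\varepsilon(t)} .
\]
Let $L\to\infty$ and then $t\to0$. \qed

\medskip
The hard constraints of the model prevent a direct comparison of two boundary conditions. The next lemma replaces that comparison in the Imry--Ma argument.

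\begin{lemma}\label{l:sub}
There are a constant $K$ and vectors $m\in[0,1]^{\Lambda_L}$, depending on $(\omega,\Gamma^1,\Gamma^2)$, such that a.s.
\begin{equation}\label{sub}
\log\int e^{u\cdot M}\Gamma^1(dM)\ge u\cdot m-KL\qquad\text{for all }u\in\R^{\Lambda_L},
\end{equation}
and $\E\sum_{e\in\Lambda_L}\big(m_e-\frac12(\Gamma^1_e+\Gamma^2_e)\big)^2=o(n)$.
\end{lemma}

\noindent\textbf{Proof.} Draw $(M,M')$ from $\Gamma^1\otimes\Gamma^2$. There is at most one path, and $M^*$ has slope $v$ by (c). Let $\mathcal G$ be the event that $M^*$ has a raising cycle $\mathcal C$ in $Q_{3L}$, with $\Lambda_L$ strictly inside it, such that
\[
\sum_{e\in\mathcal C}(1+|\omega_e|)\le K_1L .
\]
Lemma \ref{l:wall} provides $cL$ disjoint cycles. By the law of large numbers, their total cost is at most $CL^2$ with probability tending to one. So $\Prob(\mathcal G)\to1$ if $K_1$ is large.

If $\mathcal G$ holds and a path has an edge in $\Lambda_L$, perform the surgery along the first such cycle in some fixed ordering. Otherwise do nothing. This finite change multiplies the weight of the pair by a factor between $e^{-K_1L}$ and $e^{K_1L}$.

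A preimage of a given pair is determined by $\mathcal C$ and by the old orientations of the at most $K_1L$ loops that meet $\mathcal C$. So each pair has at most $1+CL^2(2q)^{K_1L}$ preimages. By the Gibbs property, the law of the new pair has density at most $e^{KL}$ with respect to $\Gamma^1\otimes\Gamma^2$.

Now reverse each loop that meets $\Lambda_L$ independently with probability $1/2$. This preserves $\Gamma^1\otimes\Gamma^2$, and so it preserves the bound on the density. Let $m$ be the mean of the resulting first matching on $\Lambda_L$. Jensen's inequality gives (\ref{sub}).

Neither operation changes $M+M'$ on $\Lambda_L$. On $\mathcal G$, Lemma \ref{l:surg}(i) shows that after the first operation every edge of $M\triangle M'$ in $\Lambda_L$ lies on a loop. The second operation then gives the two matchings equal means on $\Lambda_L$. Hence
\[
\big|m_e-\tfrac12(\Gamma^1_e+\Gamma^2_e)\big|\le(\Gamma^1\otimes\Gamma^2)(\mathcal G^c),
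\]
and the right side has expectation $o(1)$. \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{l:IM}.} We take $i=2$. Since $|\psi''|\le1$ and $0\le m_e,\beta_e\le1$,
\[
m_e\beta_e\big(\psi(z_e+u_e)-\psi(z_e)\big)\ge m_es_eu_e-u_e^2/2 .
\]
So (\ref{F}) and (\ref{sub}) give $F_1(z+u)-F_1(z)\ge u\cdot(Sm+z)-KL$ for all $u$. Average this over $\xi^1$, keeping $\mathcal O$, $\xi^2$ and $z$ fixed. We obtain a vector $g(z)$, depending also on $\mathcal O$ and $\xi^2$, such that
\begin{equation}\label{g}
\begin{gathered}
\bar F(z+u)-\bar F(z)\ge u\cdot g(z)-KL\quad\text{for all $u$},\\
\E\big|g-\tfrac12(\nabla\bar F+\nabla F_2)\big|^2=o(n).
\end{gathered}
\end{equation}

For $x\in\R^\Lambda$, let $\E^x$ be the average over a Gaussian vector $z$ with mean $e^{-t}x$ and covariance $(1-e^{-2t})I$. Thus $U_tg(x)=\E^xg$. Let $\kappa(x)$ be the largest eigenvalue of the covariance matrix of $\nabla\bar F(z)$ under $\E^x$.

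Fix $T>0$. Shifting $z$ by a vector $u$ with $|u|\le T$ multiplies its law by a density of variance at most $C_{t,T}^2$, which does not depend on $n$. Testing against unit vectors, we get
\[
\big|\E^x\nabla\bar F(z+u)-\E^x\nabla\bar F(z)\big|\le C_{t,T}\,\kappa(x)^{1/2}.
\]
Apply $\E^x$ to the first line of (\ref{g}), and write the increment of $\bar F$ as an integral of its gradient. For $|u|=T$ this yields
\[
u\cdot U_t(g-\nabla\bar F)(x)\le KL+TC_{t,T}\,\kappa(x)^{1/2}.
\]
The vector $u$ may depend on $x$. Choosing it parallel to $U_t(g-\nabla\bar F)(x)$ gives
\begin{equation}\label{fin}
|U_t(g-\nabla\bar F)(x)|\le KL/T+C_{t,T}\,\kappa(x)^{1/2}.
\end{equation}

We now show that $\E\kappa=o(n)$, where $x$ is a standard Gaussian vector. Let $b^{(r)}_e$ be the conditional expectation of the variable $b_e$ in (\ref{b}), given the marks within distance $r$ of $e$. Then $\max_e\E(b_e-b_e^{(r)})^2\to0$ as $r\to\infty$. Under $\E^x$, the variables $b_e^{(r)}$ have bounded variances, and they are independent at distances greater than $2r$. Their covariance matrix therefore has norm at most $Cr^2$. Hence
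\[
\E\kappa\le Cr^2+2n\max_e\E(b_e-b_e^{(r)})^2,
\]
which gives $\E\kappa=o(n)$.

Finally, $n=4qL^2$; this is where the dimension enters the estimate. From (\ref{fin}) we obtain
\[
\limsup_{L\to\infty}\frac1n\,\E|U_t(g-\nabla\bar F)|^2\le\frac{C}{T^2}
\]
for every $T$, so the left side is zero. The second line of (\ref{g}) and the contractivity of $U_t$ in $L^2$ complete the proof. \qed

\begin{thebibliography}{99}
\bibitem{Ag} A. Aggarwal, Universality for lozenge tiling local statistics, Ann. of Math. 198 (2023), 881--1012.
\bibitem{AW} M. Aizenman, J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, Comm. Math. Phys. 130 (1990), 489--528.
\bibitem{BPZ} A. Bufetov, L. Petrov, P. Zografos, Domino tilings of the Aztec diamond in random environment and Schur generating functions, arXiv:2507.08560.
\bibitem{BK} R. M. Burton, M. Keane, Density and uniqueness in percolation, Comm. Math. Phys. 121 (1989), 501--505.
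\bibitem{CO} J. L. Cardy, S. Ostlund, Random symmetry-breaking fields and the XY model, Phys. Rev. B 25 (1982), 6899--6909.
\bibitem{Ch} S. Chatterjee, Superconcentration and Related Topics, Springer, 2014.
\bibitem{CKP} H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001), 297--346.
\bibitem{DHP} P. Dario, M. Harel, R. Peled, Quantitative disorder effects in low-dimensional spin systems, Comm. Math. Phys. 405 (2024).
\bibitem{DVP} M. Duits, R. Van Peski, The Gamma-disordered Aztec diamond, arXiv:2512.03033.
\bibitem{Ge} H.-O. Georgii, Gibbs Measures and Phase Transitions, 2nd ed., de Gruyter, 2011.
\bibitem{Go} V. Gorin, Lectures on Random Lozenge Tilings, Cambridge University Press, 2021.
\bibitem{IM} Y. Imry, S.-K. Ma, Random-field instability of the ordered state of continuous symmetry, Phys. Rev. Lett. 35 (1975), 1399--1401.
\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006), 1019--1056.
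\bibitem{KR} K. Krishnan, G. Ray, Uniqueness and CLT for the ground state of the disordered monomer-dimer model on $\Z^d$, Int. Math. Res. Not. 2025, no.~12, rnaf169.
\bibitem{LS} W.-K. Lam, A. Sen, Central limit theorem in disordered monomer-dimer model, arXiv:2208.02151.
\bibitem{LT} P. Lammers, M. Tassy, Macroscopic behavior of Lipschitz random surfaces, Probab. Math. Phys. 5 (2024).
\bibitem{Mi} A. A. Middleton, Numerical investigation of the thermodynamic limit for ground states in models with quenched disorder, Phys. Rev. Lett. 83 (1999), 1672--1675.
\bibitem{MT} Q. Moulard, F. Toninelli, Dimers with layered disorder, arXiv:2507.11964.
\bibitem{NS97} C. M. Newman, D. L. Stein, Metastate approach to thermodynamic chaos, Phys. Rev. E 55 (1997), 5194--5211.
\bibitem{NS01} C. M. Newman, D. L. Stein, Are there incongruent ground states in 2D Edwards--Anderson spin glasses?, Comm. Math. Phys. 224 (2001), 205--218.
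\bibitem{NS25} C. M. Newman, D. L. Stein, Ground state excitations and energy fluctuations in short-range spin glasses, arXiv:2510.27507.
\bibitem{Sh} S. Sheffield, Random Surfaces, Ast\'erisque 304 (2005).
\bibitem{ZLH} C. Zeng, P. L. Leath, T. Hwa, Thermodynamics of mesoscopic vortex systems in 1+1 dimensions, Phys. Rev. Lett. 83 (1999), 4860--4863.
\end{thebibliography}

\end{document}
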